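\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\bW}{\overline{\mathbb{W}}}
\newcommand{\bP}{\bar{P}}
\newcommand{\bF}{\overline{\mathcal{F}}_\beta}
\newcommand{\ER}{\mathcal{E}_R}
\newcommand{\PN}{\mathbb{P}_{N,\beta}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\ent}{\mathsf{ent}}
\newcommand{\bent}{\overline{\mathsf{ent}}}
\newcommand{\Emp}{\overline{\mathrm{Emp}}_N}
\newcommand{\config}{\mathrm{Config}}
\newcommand{\Sp}{\mathsf{S}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Empirical fields of Riesz gases beyond the Coulomb threshold]{Large Deviations for Empirical Fields of Riesz Gases beyond the Coulomb Threshold}
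\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ confined particles in $\R^d$ with a Riesz interaction of exponent $s$, logarithmic if $s=0$. We prove a large deviation principle at speed $N$ for the tagged empirical field in the whole range $-\min(2,d)<s<d$. Lebl\'e and Serfaty obtained it for $\max(0,d-2)\le s<d$. The principle holds in a stronger topology, the equilibrium density only has to belong to some $L^p$, and the energy in the rate function is an explicit functional of the pair correlation.

In the same range we obtain the next-order term of the free energy and of the ground state energy, the thermodynamic limit of jellium, and the existence of the second-order constant for the minimal Riesz energy on the sphere.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General setting}
Throughout the paper $d\ge1$ and
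\begin{equation}\label{range}
-\min(2,d)<s<d,\qquad
g(x):=\begin{cases}\operatorname{sgn}(s)\,|x|^{-s}& s\neq0,\\ -\log|x| & s=0.\end{cases}
\end{equation}
Given a confining potential $V$ and $\beta>0$, the energy of $X_N=(x_1,\dots,x_N)\in(\R^d)^N$ and the Gibbs measure are
\[
\mathcal H_N(X_N):=\sum_{i\ne j}g(x_i-x_j)+N\sum_iV(x_i),\qquad
d\PN:=\frac1{Z_{N,\beta}}e^{-\frac\beta2N^{-s/d}\mathcal H_N}\,dX_N .
\]
The Coulomb interaction is $s=d-2$. The range \eqref{range} contains the logarithmic gas in every dimension, as well as interactions that grow like a power of the distance.

\subsection{The macroscopic and microscopic behavior}
At the macroscopic scale the particles follow the equilibrium measure $\mu$, the minimizer among probability measures of
\[
\mathcal I_V(\mu):=\iint g(x-y)\,d\mu(x)\,d\mu(y)+\int V\,d\mu .
\]
We assume that it has a density, also written $\mu$, and a compact support $\Sigma$. To see the microscopic arrangement we set $X_N':=\sum_i\delta_{N^{1/d}x_i}$. This is an element of the space $\config$ of locally finite point configurations. With $\theta_y$ the translation by $-y$, the \emph{tagged empirical field} of \cite{LS} is
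\begin{equation}\label{emp}
\Emp:=\frac1{|\Sigma|}\int_\Sigma\delta_{(x,\ \theta_{N^{1/d}x}X_N')}\,dx .
\end{equation}
It is a \emph{tagged process}: a probability measure $\bP=|\Sigma|^{-1}dx\,P^x(d\Cc)$ on $\Sigma\times\config$.

Write $\square_\ell:=(-\ell/2,\ell/2)^d$. A \emph{local observable} is a bounded Borel function $f(x,\Cc)$ that depends on $\Cc$ only through its restriction to some $\square_\ell$. The \emph{$\tau$-topology} is generated by the maps $\bP\mapsto\bP(f):=\int f\,d\bP$, where $f$ is a local observable. It is finer than the weak topology.

\subsection{Main result: large deviation principle and thermodynamic limit}
If $P^x$ is stationary for a.e.\ $x$, we call $\bP$ stationary and set
\[
\bW(\bP):=\int_\Sigma\W(P^x,\mu(x))\,dx,\qquad \bent(\bP):=\int_\Sigma\ent[P^x]\,dx,\qquad
\bF:=\frac\beta2\bW+\bent .
\]
Otherwise $\bF(\bP):=+\infty$. Here $\ent$ is the specific relative entropy with respect to the Poisson process, and $\W$ is the energy per unit volume defined in Section \ref{sec:W}. For a process $P$ with intensity $m$ and two-point function $\rho_2$,
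\[
\W(P,m)=\lim_{R\to\infty}\Big(\int_{\R^d}g_R\,(\rho_2-m^2)-m\gamma_R\Big),
\]
where $g_R$ is a Gaussian cutoff of $g$ at distance $R$ and $\gamma_R$ is an explicit constant.

The assumptions (H1) and (H2) are stated in Section \ref{sec:ass}. In essence they require that $\mu\in L^p$ for some $p>\max(1,\frac d{d-s})$.

\begin{theo}[Large deviation principle]\label{th:main}
Assume \eqref{range}, \textup{(H1)} and \textup{(H2)}, and let $\beta>0$. Then $\bF$ has $\tau$-compact sublevel sets and a finite minimum. With $I:=\bF-\min\bF$, every weakly Borel set $A$ of tagged processes satisfies
\[
-\inf_{\mathring A}I\le\liminf_{N\to\infty}\frac1N\log\PN(\Emp\in A)\le
\limsup_{N\to\infty}\frac1N\log\PN(\Emp\in A)\le-\inf_{\overline A}I ,
\]
where the interior and the closure are taken in the $\tau$-topology.
\end{theo}

This improves \cite[Theorem 1]{LS} in three ways.
\begin{itemize}
\item The condition $s\ge\max(0,d-2)$ is replaced by $s>-\min(2,d)$. Remark \ref{rem:end} explains what happens at this endpoint.
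\item Nothing is assumed about the regularity of $\mu$ or of $\partial\Sigma$, nor about the rate at which $\mu$ vanishes. The density may be unbounded. This is needed for hard edges, and for the quadratic potential when $s<d-2$.
\item The weak topology is replaced by the $\tau$-topology. A statement of this kind was expected in \cite[Section 7]{LS}.
\end{itemize}
A large deviation principle determines its rate function. So where both theorems apply, $I$ is the rate function of \cite{LS}, now written without electric fields.

\begin{coro}[Next-order expansion]\label{cor:Z}
Under the same assumptions,
\[
\log Z_{N,\beta}=-\frac\beta2N^{2-\frac sd}\mathcal I_V(\mu)+\1_{s=0}\frac\beta{2d}N\log N-N\big(\min\bF+1-|\Sigma|\big)+o(N).
\]
Moreover, with $\mathsf f(b):=\inf_P\{\frac b2\W(P,1)+\ent[P]\}$,
\begin{equation}\label{minF}
\min\bF+1-|\Sigma|=\int_{\{\mu>0\}}\mu\,\mathsf f(\beta\mu^{s/d})+\Big(1-\1_{s=0}\frac\beta{2d}\Big)\int\mu\log\mu .
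\end{equation}
\end{coro}

\subsection{Ground states, jellium and the sphere}
Let $e_{d,s}:=\inf_P\W(P,1)$. This constant is finite by Lemma \ref{lem:W}.

\begin{coro}[Ground state energy]\label{cor:min}
Assume in addition that the function $\zeta$ of \textup{(H1)} is nonnegative everywhere. Then
\[
\inf\mathcal H_N=N^2\mathcal I_V(\mu)-\1_{s=0}\frac Nd\Big(\log N+\int\mu\log\mu\Big)+N^{1+\frac sd}\Big(e_{d,s}\int\mu^{1+\frac sd}+o(1)\Big).
\]
In particular, let $\Omega$ be any compact set of volume $1$. The minimal energy of $N$ points in $N^{1/d}\Omega$ with a uniform neutralizing background is $e_{d,s}N+o(N)$.
\end{coro}

Lewin, Lieb and Seiringer \cite{LLS2} conjectured that jellium has a thermodynamic limit for all $-2\le s<d$. The last statement proves this in the range \eqref{range}, for dilates of a fixed domain.

The construction behind Theorem \ref{th:main} is insensitive to curvature, and it also gives the following result.

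\begin{theo}[Minimal energy on the sphere]\label{th:sphere}
Assume \eqref{range}, and let $\mathbb S\subset\R^{d+1}$ be a round sphere of area $1$. Then
\[
\min_{x_1,\dots,x_N\in\mathbb S}\ \sum_{i\ne j}g(x_i-x_j)=N^2\iint_{\mathbb S\times\mathbb S}g(x-y)\,dx\,dy-\1_{s=0}\frac{N\log N}d+N^{1+\frac sd}\big(e_{d,s}+o(1)\big).
\]
For $d=8$ and $d=24$, let $\zeta_{\mathbb L}$ be the Epstein zeta function of the $E_8$ lattice and of the Leech lattice respectively. Then $e_{d,s}=\operatorname{sgn}(s)\zeta_{\mathbb L}(s)$ for $s\ne0$, and $e_{d,0}=\zeta_{\mathbb L}'(0)$.
\end{theo}

Brauchart, Hardin and Saff \cite{BHS} conjectured the existence of this constant, and its value in dimensions $2$, $4$, $8$ and $24$. The values above rely on the universal optimality theorem of \cite{CKMRV}. The same deduction applies for $d=2$ if one uses the universal optimality of the triangular lattice announced in the preprint \cite{OAI}.

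\subsection{Related works}
The closest work is that of Lebl\'e and Serfaty \cite{LS}, from which we take the observable and the form of the rate function. Their proof builds on \cite{SS,PS}. It writes the energy as the integral of a squared electric field, in one more dimension if necessary, and localizes it by screening. This requires a second-order local operator, which explains the restriction $s\ge d-2$.

For Coulomb gases the principle was later localized to small averaging scales \cite{L2,AS}. Local laws for $d-2<s<d$ are proved in \cite{PeS}. We do not address such local statements. Other extensions concern the short-range case $s>d$ \cite{HLSS} and general interactions at high temperature \cite{PG}. A principle for bounded measurable local observables is proved for the quantum quasi-one-dimensional jellium in \cite{HJJ}. For surveys, see \cite{Ser,Lew}.

To our knowledge, neither the large deviation principle nor the existence of the next-order constants was known for $s<d-2$. On the sphere, the order of the second term is classical; see \cite{BGHM} for the present state of the question. For $d\ge2$ and $s<d$, the only case of convergence of its coefficient that we know of is $d=2$, $s=0$ \cite{BS}. The passage from universal optimality to renormalized energies was made in \cite{PS2} for $s\ge d-2$.

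Energies of point processes were expressed through pair correlations in \cite{L1}. Their link with the spectral measure was studied in the planar Coulomb case in \cite{SWY,HL}.

\subsection{Outline of the proof, plan of the paper}
We write $g$ as a superposition of Gaussians, a classical device in the spirit of Ewald summation and of \cite{FL}. Each scale then contributes a square, and the lower bound on the energy follows from Fatou's lemma.

The difficulty is the converse. We must build $N$-point configurations that resemble a given process and have the right energy and entropy. By the Gibbs variational principle, it is enough to control the \emph{expected} energy of a random configuration. We proceed in three steps.
\begin{enumerate}
\item In a large cube, we multiply a sample of the process by a smooth cutoff. We then add a small continuous charge, so that the total mass is deterministic and the mean is exactly the background. A spectral estimate shows that this costs almost no energy when $s>-2$. The smoothness matters: a sharp cut of a crystal of side $L$ can leave a surface charge with energy of order $L^{2d-2-s}$, which exceeds the volume when $s<d-2$.
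\item We fill the domain with independent blocks of this kind. Their charges are centered, so their expected interaction is exactly zero, whatever the range of $g$.
\item The resulting measure has fractional atoms and a continuous part. We round it to $N$ unit charges by a martingale that runs up a dyadic tree. The long-range cost is summable over the levels when $s>-\min(2,d)$.
\end{enumerate}
The cancellation in the second step is the one behind the subadditivity of the uniform electron gas \cite{LLS1}. The use of a fluid layer to absorb boundary charges comes from the floating crystal of \cite{LLS2}; see also \cite{CP}. The elementary move in the third step is that of pivotal sampling and dependent rounding \cite{DT,Sri}. What we add is the block estimate for an arbitrary process of finite energy, the energy estimate for the rounding, and their combination with a control of the entropy.

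Section \ref{sec:def} gives the definitions, and Section \ref{sec:prelim} the basic properties of the energy. Section \ref{sec:main} derives Theorem \ref{th:main} and its corollaries from two propositions. The first is proved in Sections \ref{sec:tools} and \ref{sec:constr}, and the second in Section \ref{sec:lower}. Section \ref{sec:sphere} proves Theorem \ref{th:sphere}.

\subsection{Open questions}
\begin{itemize}
\item Do local laws hold for $s<d-2$, and does the principle hold at mesoscopic averaging scales?
\item For $s\le d-4$ the quadratic potential has an equilibrium measure carried by a sphere \cite{CMSVW}. What replaces Theorem \ref{th:main} in that case?
\end{itemize}

\section{Assumptions and main definitions}\label{sec:def}

\subsection{The assumptions}\label{sec:ass}
The potential $V:\R^d\to(-\infty,+\infty]$ is Borel and satisfies the following.
\begin{description}
\item[(H1) Equilibrium measure] There are a compactly supported probability density $\mu\in L^p(\R^d)$, with $\max(1,\frac d{d-s})<p<\infty$, and a constant $c_V$, such that
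\[
\zeta:=g*\mu+\tfrac V2-c_V
\]
is nonnegative a.e.\ and vanishes $\mu$-a.e.
\item[(H2) Confinement] The set $\{\zeta=0\}$ is bounded, and $\int e^{-b\zeta}<\infty$ for some $b>0$.
\end{description}
The conditions on $\zeta$ in (H1) are the Euler--Lagrange conditions for $\mathcal I_V$. The assumptions of \cite{LS} imply (H1) and (H2); see \cite[Sections 2.2 and 4.1]{LS}. Here are some further examples.
\begin{itemize}
\item Any $\mu$ as above, with $V=-2g*\mu$ on a compact set containing $\Sigma$ and $V=+\infty$ elsewhere.
\item One-dimensional log-gases with inverse square root singularities at hard edges.
\item $V=|x|^2$ with $d\le4$ and $s>d-4$. Then $\mu\propto(r^2-|x|^2)_+^{1-(d-s)/2}$ for some $r>0$; see \cite{CMSVW} and the references there.
\end{itemize}

We fix two exponents once and for all:
\begin{equation}\label{exps}
\alpha:=1-\frac1p,\qquad \max(0,-s)<a<\min(2,d).
\end{equation}
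Then $0<\alpha<1$, $d\alpha>s$ and $1+\alpha\le p$. In particular, $g*\mu$ is locally bounded by H\"older's inequality.

\subsection{Decomposing the interaction}
Let $\phi_t(x):=e^{-\pi|x|^2/t^2}$ and $\psi_t:=\phi_t^2$. With $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, we have
\[
\phi_t=(2/t)^d\,\psi_t*\psi_t,\qquad \hat\phi_t(\xi)=t^de^{-\pi t^2|\xi|^2}.
\]
Let $d\lambda(t):=c_st^{-s-1}dt$, where $c_s:=2\pi^{s/2}/|\Gamma(s/2)|$ for $s\neq0$ and $c_0:=1$. Set
\[
g_R:=\int_0^R\phi_t\,d\lambda(t),\qquad
\gamma_R:=\begin{cases}c_sR^{-s}/s&s\ne0,\\ -\log R+\frac12(\gamma_{\rm Euler}+\log\pi)&s=0.\end{cases}
\]
The function $g_R$ is positive and integrable, and $\gamma_1-\gamma_R=\int_1^Rd\lambda$. Euler's integral for $\Gamma$, or Frullani's integral if $s=0$, gives
\begin{equation}\label{decomp}
g(x)=g_R(x)+\gamma_R-\int_R^\infty(1-\phi_t(x))\,d\lambda(t).
\end{equation}
The last integral converges and is continuous in $x$, because $s>-2$.

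\subsection{The next-order energy: finite configurations}
Points of a configuration are counted with multiplicity. Let $\nu$ consist of finitely many weighted points plus a measure without atoms. We write $h[\nu]$ for $\iint h(x-y)\,d\nu\,d\nu$ with the interaction of each point with itself omitted.

If $\nu$ is compactly supported and \emph{neutral}, that is, of total mass zero, we set
\begin{equation}\label{DR}
D_R(\nu):=\int_R^\infty\!\!\iint\phi_t(x-y)\,d\nu\,d\nu\,d\lambda(t),\qquad \ER(\nu):=g_R[\nu]+D_R(\nu).
\end{equation}
Self-interactions are included in $D_R$, so it is a nonnegative quadratic form. In Fourier variables,
\[
D_R(\nu)=\int q_R|\hat\nu|^2,\qquad q_R(\xi):=c_s|\xi|^{s-d}\int_{R|\xi|}^\infty u^{d-s-1}e^{-\pi u^2}du,\qquad q_R(0):=+\infty .
\]

Let $\mu'(y):=\mu(N^{-1/d}y)$, a density of mass $N$. The next-order energy is $F_N:=g[X_N'-\mu']$. By \eqref{decomp}, for every $R>0$,
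\begin{equation}\label{FR}
F_N=\ER(X'_N-\mu')-N\gamma_R .
\end{equation}
Substituting $V=2(\zeta-g*\mu+c_V)$ in $\mathcal H_N$ and rescaling gives the splitting formula of \cite{SS,PS}:
\begin{equation}\label{split}
\mathcal H_N=N^2\mathcal I_V(\mu)-\1_{s=0}\frac{N\log N}d+N^{s/d}F_N+2N\sum_i\zeta(x_i).
\end{equation}
Hence, for a normalizing constant $K_{N,\beta}$,
\begin{equation}\label{gibbs}
d\PN=\frac1{K_{N,\beta}}e^{-\frac\beta2F_N}\,d\pi_N^{\otimes N},\qquad d\pi_N:=e^{-\beta N^{1-s/d}\zeta(x)}dx .
\end{equation}
By (H2), the total mass of $\pi_N$ is bounded for large $N$.

\subsection{The renormalized energy}\label{sec:W}
The space $\config$ carries the vague topology. For a stationary point process $P$ and $m\ge0$, let
\[
v_t(P,m):=(2/t)^d\,\E_P\Big[\Big(\int\psi_t\,(d\Cc-m\,dx)\Big)^2\Big]\in[0,+\infty].
\]
If $P$ has intensity $m$, we define
\begin{equation}\label{defW}
\W(P,m):=\int_0^1\big(v_t(P,m)-m\big)\,d\lambda(t)+\int_1^\infty v_t(P,m)\,d\lambda(t)-m\gamma_1 .
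\end{equation}
Otherwise $\W(P,m):=+\infty$. Lemma \ref{lem:W} shows that \eqref{defW} makes sense. For $h\ge0$ we also write $U_P(h)$ for the expected sum of $h(x-y)$ over ordered pairs of distinct points $x,y$ of $\Cc$ with $x\in\square_1$.

\subsection{The specific relative entropy}
We write $\Ent(\cdot|\cdot)$ for the relative entropy, $\Pi^u$ for the Poisson process with intensity function $u$, and $P_\ell$ for the restriction of $P$ to $\square_\ell$. For stationary $P$, superadditivity gives (see \cite{GZ})
\[
\ent[P]:=\lim_{\ell\to\infty}\ell^{-d}\Ent(P_\ell|\Pi^1_\ell)=\sup_\ell\ell^{-d}\Ent(P_\ell|\Pi_\ell^1).
\]
The empty process has $\ent[\delta_\varnothing]=1$ and $\W(\delta_\varnothing,0)=0$.

Suppose that a finite random configuration $Z$ has density $j_Z$ with respect to $\sum_n\frac1{n!}dy_1\cdots dy_n$. Then, for integrable $u$,
\begin{equation}\label{janossy}
\Ent(Z|\Pi^u)=\E\Big[\log j_Z(Z)-\sum_{y\in Z}\log u(y)\Big]+\int u .
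\end{equation}
If $X_N$ has a symmetric law $Q$ with a density, then
\begin{equation}\label{stirling}
j_{X_N'}(X'_N)=\frac{N!}{N^N}\frac{dQ}{dX_N}(X_N),\qquad \log\frac{N!}{N^N}=-N+o(N).
\end{equation}

\begin{lem}\label{lem:top}
Suppose that tagged processes $\bP_n$ converge weakly to $\bP$, and that
\[
\limsup_n\int_\Sigma\Ent\big((P^x_n)_\ell|\Pi^1_\ell\big)\,dx<\infty\quad\text{for every }\ell .
\]
Then $\bP_n\to\bP$ in the $\tau$-topology.
\end{lem}
\begin{proof}
Fix $\ell$. For large $n$, the restrictions of $\bP_n$ to $\square_\ell$ have uniformly integrable densities with respect to $dx\otimes\Pi^1_\ell$. The restriction of $\bP$ also has a density, by lower semicontinuity of the entropy. A bounded Borel function is a limit in $(dx\otimes\Pi^1_\ell)$-measure of uniformly bounded continuous functions. By uniform integrability, the error made in replacing it by these is small uniformly in $n$.
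\end{proof}

\section{Preliminaries on the energy}\label{sec:prelim}

\subsection{Stability}
Let
\[
J_t:=\frac1N\iint\phi_t(x-y)\,d(X_N'-\mu')\,d(X_N'-\mu')=\frac{(2/t)^d}N\int\big(\psi_t*(X_N'-\mu')\big)^2 .
\]
Then \eqref{FR} with $R=1$ reads
\begin{equation}\label{FJ}
\frac{F_N}N=\int_0^1(J_t-1)\,d\lambda(t)+\int_1^\infty J_t\,d\lambda(t)-\gamma_1 .
\end{equation}
The next estimate is in the spirit of \cite{LSY}. For a uniform background, stability is proved in \cite{LLS2}.

\begin{lem}\label{lem:stab}
For every $X_N$ and $t>0$ we have $J_t-1\ge-C\|\mu\|_pt^{d\alpha}$. In particular $F_N\ge-CN$.
\end{lem}
\begin{proof}
Let $A:=\psi_t*X_N'$, $B:=\psi_t*\mu'$ and $A_2:=\psi_t^2*X_N'$. Then $A_2\le\min(A,A^2)$ and $(2/t)^d\int A_2=N$. We claim that
\[
(A-B)^2-A_2\ge-8B\min(A,1).
\]
If $A\le4$, the left side is at least $-2AB$. If $A>4$ and $B\le A/2$, it is at least $A^2/4-A\ge0$. If $A>4$ and $B>A/2$, it is at least $-A\ge-2B$. This proves the claim.

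By the inequalities of H\"older and Young,
\[
\int B\min(A,1)\le\|B\|_p\Big(\int A\Big)^\alpha\le t^dN^{1/p}\|\mu\|_p\,(Nt^d)^\alpha .
\]
This gives the first assertion. The second follows from \eqref{FJ}, since $d\alpha>s$.
\end{proof}

\subsection{Some properties of the renormalized energy}
Set $\bar q(r):=r^{s-d}(1+r)^{-d}$. For $R\ge1$ we have $q_R(\xi)\le C\bar q(|\xi|)$.

\begin{lem}\label{lem:W}
Let $P$ be stationary and $m\ge0$.
\begin{enumerate}
\item If $\int_1^\infty v_t(P,m)\,d\lambda<\infty$, then $P$ has intensity $m$.
\item If $P$ has intensity $m$, then $v_t-m\ge-m^{1+\alpha}t^{d\alpha}$. Hence $\W(P,m)\ge-C(m+m^{1+\alpha})$. Moreover, as $R\to\infty$,
\begin{equation}\label{WR}
\W_R(P,m):=U_P(g_R)-m^2\!\int g_R-m\gamma_R\ \nearrow\ \W(P,m).
\end{equation}
\item If $\W(P,m)<\infty$, there is a positive measure $\Sp$ such that $\E_P|\int f\,(d\Cc-m\,dx)|^2=\int|\hat f|^2d\Sp$ for all Schwartz functions $f$. It satisfies
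\begin{equation}\label{spec}
\W(P,m)=\W_R(P,m)+\int q_R\,d\Sp,\qquad \Sp(\{0\})=0,\qquad\int\bar q(|k|)\,d\Sp(k)<\infty .
\end{equation}
\item If $P$ has intensity $m>0$ and $P'$ is its image under the dilation by $m^{1/d}$, then
\begin{align*}
\W(P,m)&=m^{1+\frac sd}\W(P',1)-\1_{s=0}\frac{m\log m}d,\\
\ent[P]&=m\,\ent[P']+1-m+m\log m .
\end{align*}
\item For every $m>0$ there is a process $P$ with $\W(P,m)\le C(1+m)$ and $\ent[P]\le1+m\log m$. These processes are dilates of one another. In particular $\inf\bF$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If the intensity is $m'$, Jensen's inequality gives $v_t\ge(m'-m)^2t^d$. Now use $\int_1^\infty t^dd\lambda=\infty$.

(2) Expanding the square gives $v_t-m=U_P(\phi_t)-m^2t^d$. Together with $v_t\ge0$, this yields $v_t-m\ge-m\min(1,mt^d)\ge-m(mt^d)^\alpha$. It also shows that $\W_R$ is \eqref{defW} with the second integral stopped at $R$.

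(3) Some $v_t$ is finite, so $P$ has locally finite second moments. Such a process has a spectral (Bartlett) measure $\Sp$, and the $\Sp$-masses of unit balls are bounded \cite[Section 8.2]{DVJ}. Then $v_t=\int\hat\phi_t\,d\Sp$, and integrating over $t>R$ gives the identity. Hence $\int q_1\,d\Sp<\infty$. This gives $\Sp(\{0\})=0$ and the integrability of $\bar q$ near $0$. At infinity, $\bar q(r)\le r^{s-2d}$ with $s-2d<-d$.

(4) For $b>0$ we have $g_R(x)=b^sg_{bR}(bx)$ and $\gamma_R=b^s\gamma_{bR}+\1_{s=0}\log b$. Insert this in \eqref{WR} with $b=m^{1/d}$. The identity for the entropy follows from \eqref{janossy}, as in \cite[Section 4.3]{LS}.

(5) Take a uniformly shifted grid of cubes of volume $1/m$, and put an independent uniform point in each cube. Given the shift, the mean density is $m$. Therefore, with $Y,Y'$ independent and uniform in one cube,
\[
v_t=m\big(1-\E\phi_t(Y-Y')\big)\le\min\big(m,Cm^{1-a/d}t^{-a}\big).
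\]
The energy bound follows from \eqref{exps}. Given the shift, each cube has relative entropy $\log m+1/m$. Averaging over the shift can only decrease the entropy. Finally, $\bF$ is bounded below by (2), because $1+\alpha\le p$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Statement of two intermediate results}
For a symmetric probability measure $Q$ on $(\R^d)^N$, let $\Ent_N(Q):=\Ent(Q|\pi_N^{\otimes N})$. By \eqref{gibbs},
\begin{equation}\label{var}
\Ent(Q|\PN)=\frac\beta2\E_QF_N+\Ent_N(Q)+\log K_{N,\beta}.
\end{equation}
The first two terms on the right are at least $-CN$. So if their sum is $O(N)$, each of them is.

\begin{prop}[Construction]\label{prop:up}
Let $\bP$ be stationary with $\bW(\bP)<\infty$, and let $\delta>0$. For large $N$ there are symmetric laws $Q_N$, with one-particle marginal $\mu$, such that
\[
\limsup_N\frac1N\E_{Q_N}F_N\le\bW(\bP)+\delta .
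\]
If $\bent(\bP)<\infty$ and $f_1,\dots,f_n$ are local observables, one can also ensure that
\begin{gather*}
\limsup_N\frac1N\Ent_N(Q_N)\le\bent(\bP)+1-|\Sigma|+\delta,\\
\limsup_N\E_{Q_N}\big|\Emp(f_i)-\bP(f_i)\big|\le\delta\qquad(1\le i\le n).
\end{gather*}
\end{prop}

\begin{prop}[Lower bounds]\label{prop:low}
Let $Q_N$ be symmetric laws, defined along some sequence $N\to\infty$, with $\E_{Q_N}F_N\le CN$. Along a subsequence, the means $\E_{Q_N}\Emp$ converge weakly to a stationary $\bP$, and
\[
\liminf_N\frac1N\E_{Q_N}F_N\ge\bW(\bP).
\]
If also $\Ent_N(Q_N)\le CN$, then the convergence holds in the $\tau$-topology, and
\[
\liminf_N\frac1N\Ent_N(Q_N)\ge\bent(\bP)+1-|\Sigma| .
\]
\end{prop}

\subsection{The large deviation principle: proof of Theorem \ref{th:main}}
\ \par
\textit{Step 1.} \textbf{The rate function is good.}
Let $\bF(\bP_n)\le b$ for all $n$, and fix a metric for the weak topology. By Proposition \ref{prop:up}, we can choose $N_n\to\infty$ and laws $Q_{N_n}$ whose mean tagged empirical fields are within $1/n$ of $\bP_n$, with
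\[
\frac\beta2\E_{Q_{N_n}} F_{N_n}+\Ent_{N_n}(Q_{N_n})\le N_n\Big(b+1-|\Sigma|+\frac1n\Big).
\]
By Proposition \ref{prop:low}, a subsequence of $\bP_n$ converges weakly to some $\bP$ with $\bF(\bP)\le b$. So $\{\bF\le b\}$ is weakly compact.

On this set $\bent$ is bounded. By Lemma \ref{lem:top}, the identity map from the weak topology to the $\tau$-topology is continuous on it. Hence the set is $\tau$-compact. The minimum of $\bF$ is attained, and it is finite by Lemma \ref{lem:W}.

\textit{Step 2.} \textbf{The partition function.}
By \eqref{var}, $-\log K_{N,\beta}$ is the minimum over $Q$ of $\frac\beta2\E_QF_N+\Ent_N(Q)$, and it is attained at $Q=\PN$. Proposition \ref{prop:up} bounds it above, and Proposition \ref{prop:low} bounds it below along every subsequence. Thus
\begin{equation}\label{K}
-\frac1N\log K_{N,\beta}\to\min\bF+1-|\Sigma| .
\end{equation}

\textit{Step 3.} \textbf{Lower bound.}
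Let $\bP\in\mathring A$ with $I(\bP)<\infty$. The set $A$ contains $\{\bar Q:\max_{i\le n}|\bar Q(f_i)-\bP(f_i)|<r\}$ for some local observables $f_i$ and some $r>0$. By \eqref{var}, \eqref{K} and Markov's inequality, the laws of Proposition \ref{prop:up} satisfy
\[
\limsup_N\frac1N\Ent(Q_N|\PN)\le I(\bP)+\Big(1+\frac\beta2\Big)\delta,\qquad\liminf_NQ_N(\Emp\in A)\ge1-\frac{n\delta}r .
\]
Apply the inequality $-Q(B)\log\mathbb P(B)\le\Ent(Q|\mathbb P)+\log2$ to $B=\{\Emp\in A\}$, and let $\delta\to0$.

\textit{Step 4.} \textbf{Upper bound.}
We use Csisz\'ar's conditioning argument \cite{Csi}. Let $0\le b<\inf_{\overline A}I$; if there is no such $b$, there is nothing to prove. The compact set $\mathcal K:=\{I\le b\}$ is covered by finitely many basic $\tau$-open sets disjoint from $A$. Collect the observables that define them into a bounded affine map $T(\bar Q):=(\bar Q(f_i))_{i\le n}$. There is then an open set $O\subset\R^n$ containing $T(\mathcal K)$ and disjoint from $T(A)$. So the closure of $T(A)$ is compact and disjoint from the compact set $T(\mathcal K)$. It is covered by finitely many closed balls $B$ disjoint from $T(\mathcal K)$.

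Suppose that one of these balls satisfies $\PN(T(\Emp)\in B)\ge e^{-bN}$ for infinitely many $N$. Let $Q_N$ be $\PN$ conditioned on this event, so that $\Ent(Q_N|\PN)\le bN$. By \eqref{var}, \eqref{K} and Proposition \ref{prop:low}, the means $\E_{Q_N}\Emp$ have a $\tau$-limit point $\bP\in\mathcal K$. Since $B$ is closed and convex, $T(\bP)\in B$. This is a contradiction. Therefore $\limsup\frac1N\log\PN(\Emp\in A)\le-b$. \qed

\subsection{Expansions: proof of Corollaries \ref{cor:Z} and \ref{cor:min}}
The expansion of $\log Z_{N,\beta}$ follows from \eqref{split} and \eqref{K}. For \eqref{minF}, minimize separately at each $x$, using Lemma \ref{lem:W}(4). Almost minimizers can be chosen measurably in $x$. Indeed, $\mathsf f$ is already the infimum over a countable family of processes whose pairs $(\W,\ent)$ are dense among the finite values.

For Corollary \ref{cor:min}, the laws of Proposition \ref{prop:up} have marginal $\mu$, so $\sum_i\zeta(x_i)=0$ almost surely. This and \eqref{split} give the upper bound, with $\inf\bW$ as the coefficient of $N^{1+s/d}$. For the lower bound, drop $\zeta\ge0$ and apply Proposition \ref{prop:low} to symmetrized Dirac masses at almost minimizers. By Lemma \ref{lem:W}(4),
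\[
\inf\bW=e_{d,s}\int\mu^{1+s/d}-\1_{s=0}\frac1d\int\mu\log\mu .
\]
The jellium energy is $F_N$ for $\mu=\1_\Omega$, with $V=-2g*\mu$ on $\Omega$ and $V=+\infty$ outside. \qed

\begin{remark}[The endpoints]\label{rem:end}
For $s=-2$ we have $F_N=2|\int y\,d(X_N'-\mu')|^2$, which sees only the center of mass.

For $d=1$ and $s=-1$, Corollary \ref{cor:Z} is false. In that case $F_N=2\int|(X_N'-\mu')((-\infty,y])|^2dy$. Confine the particles to two intervals of length $\frac12$ at distance $\ell$, with $\mu$ uniform on them. For odd $N$ we get $F_N\ge\ell N/2$, so $K_{N,\beta}\le e^{-\beta\ell N/4}$. However, the right side of \eqref{minF} is finite and does not depend on $\ell$.
\end{remark}

\section{Neutralization and rounding}\label{sec:tools}

\subsection{Neutral blocks}
The following statement takes the place of screening. The set $G$ is there to accommodate rough densities.

\begin{prop}\label{prop:block}
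Let $P$ be stationary, with $m>0$ and $\W(P,m)<\infty$. Let $\Cc$ have law $P$, and let $R\ge1$ and $\delta>0$. For all large $L$, and every Borel set $G\subset\square_L$ with $|\square_L\setminus G|\le L^{s-d-1}$, there is a random measure
\[
M=w\,\Cc+\rho\,dx,\qquad 0\le w\le1,\qquad\rho\ge0\text{ uniformly bounded},
\]
which is carried by $G$, is a measurable function of $\Cc\cap\square_L$, and satisfies
\begin{gather}
M(\R^d)=m|G|\ \text{ almost surely},\qquad\E M=m\1_G,\label{b1}\\
\E\Big[\int_{\square_L}(1-w)\,d\Cc+\int\rho+\int\rho^2\Big]\le\delta L^d,\label{b2}\\
\E\,\ER(M-m\1_G)\le L^d\big(\W(P,m)+m\gamma_R+\delta\big).\label{b3}
\end{gather}
\end{prop}

\begin{proof}
Fix a small $\ep>0$ and $\chi\in C_c^\infty(\square_1)$ with $0\le\chi\le1$ and $\int\chi=1-\ep$. Put $\chi_L:=\chi(\cdot/L)$. In this proof, constants $C$ may depend on $d,s,P,R$, and constants $C_\ep$ also on $\ep$ and $\chi$. All the estimates are uniform in $G$.

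\textit{Step 1.} \textbf{The charge of a block.}
Let $b:=2d-s$. From the definition of $\bar q$, for $z\ge0$,
\begin{equation}\label{peetre}
r'\le(1+z)r\quad\Longrightarrow\quad\bar q(r)\le(1+z)^b\,\bar q(r').
\end{equation}
In particular $L^{d-s}\le2^d\bar q(1/L)\le2^d(1+L|k|)^b\bar q(|k|)$ for $L\geq 1$. By \eqref{spec} and dominated convergence,
\begin{equation}\label{eL}
\eta_L:=L^{d-s}\int(1+L|k|)^{-2b}\,d\Sp(k)\to0 .
\end{equation}
The variable $\Xi:=\int\chi_L(d\Cc-m\,dx)$ satisfies
\[
\E\,\Xi^2=L^{2d}\int|\hat\chi(Lk)|^2\,d\Sp(k)\le C_\ep L^{d+s}\eta_L .
\]
Let $\mathcal G$ be the event that $|\Xi|\le\ep mL^d/2$ and that $\Cc$ has no point in $\square_L\setminus G$. By the inequalities of Chebyshev and Markov,
\begin{equation}\label{bad}
P(\mathcal G^c)\le C_\ep L^{s-d}\eta_L+mL^{s-d-1}=o(L^{s-d}).
\end{equation}

\textit{Step 2.} \textbf{Definition of the block.}
Set $w:=\1_{\mathcal G}\chi_L$ and $A:=w\Cc$. The measure $\E A$ has a density at most $m\chi_L\1_G$. So the deterministic function $r:=m\1_G-\E A$ satisfies $0\le r\le m$. Define
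\[
n:=m|G|-A(\R^d),\qquad\sigma:=\frac r{\int r},\qquad\rho:=n\sigma,\qquad M:=A+\rho .
\]
For large $L$ we always have $0\le n\le mL^d$, and on $\mathcal G$ we have $n\le\frac32\ep mL^d$. Together with \eqref{bad} and $\E A\le m\chi_L$, this gives
\[
\tfrac12\ep mL^d\le\int r=\E n\le2\ep mL^d .
\]
In particular $\E\rho=r$, and \eqref{b1} follows. We also get
\begin{equation}\label{rho}
\sigma\le\frac2{\ep L^d},\qquad\rho\le\frac{2m}\ep,\qquad\rho\le3r\ \text{ on }\mathcal G .
\end{equation}
Hence $\E\int\rho^2\le9m\int r+(2m/\ep)^2L^dP(\mathcal G^c)\le C\ep L^d$ for large $L$. Moreover $\E\int_{\square_L}(1-w)\,d\Cc=m|\square_L\setminus G|+\int r$. So \eqref{b2} holds if $\ep$ is small.

\textit{Step 3.} \textbf{Short-range energy.}
By \eqref{b1},
\[
\E\,g_R[M-m\1_G]=\E\,g_R[M]-m^2g_R[\1_G]=\E\,g_R[M]-m^2L^d\Big(\int g_R+o(1)\Big).
\]
We bound the three parts of $g_R[M]$. First, $\E g_R[A]\le L^dU_P(g_R)$. Second, $A$ vanishes off $\mathcal G$, so by \eqref{rho}
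\[
\E\int(g_R*\rho)\,dA\le3\int(g_R*r)\,d\E A\le3m\|g_R\|_1\int r .
\]
Third, $g_R[\rho]\le\|g_R\|_1\int\rho^2$. Altogether,
\begin{equation}\label{short}
L^{-d}\,\E\,g_R[M-m\1_G]\le U_P(g_R)-m^2\int g_R+C\ep+o(1).
\end{equation}

\textit{Step 4.} \textbf{Long-range energy: reduction.}
Let $T\nu:=\nu-\nu(\R^d)\sigma$. This is a deterministic linear map into neutral measures, and $M-m\1_G=T(A-\E A)$. A variance is at most the second moment about any other point, so
\begin{align*}
\E D_R(M-m\1_G)&\le\E D_R\big(T(A-m\chi_L)\big)\\
&\le\E D_R\big(T(\chi_L(\Cc-m))\big)+P(\mathcal G^c)\,D_R\big(T(m\chi_L)\big).
\end{align*}
We have $T(m\chi_L)=f(\cdot/L)$, where $f$ is supported in $\square_1$, has integral zero, and is bounded by $3m/\ep$. Thus $|\hat f(u)|\le C_\ep|u|$ and $\|\hat f\|_2\le C_\ep$. Since $-2<s<d$,
\[
D_R\big(T(m\chi_L)\big)\le CL^{2d-s}\int|u|^{s-d}|\hat f(u)|^2du\le C_\ep L^{2d-s}.
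\]
By \eqref{bad}, the contribution of $\mathcal G^c$ is $o(L^d)$.

\textit{Step 5.} \textbf{Long-range energy: the spectral estimate.}
The Fourier transform of $T(\chi_L(\Cc-m))$ at $\xi$ is the integral of $\chi_L(x)(e^{-2\pi ix\cdot\xi}-\hat\sigma(\xi))$ against $\Cc-m$. Put $\xi=u/L$ and $\varsigma(u):=\hat\sigma(u/L)$. By the definition of $\Sp$,
\[
L^{-d}\,\E D_R\big(T(\chi_L(\Cc-m))\big)=\|h\|_L^2:=\iint q_R(u/L)\,|h(u,k)|^2\,du\,d\Sp(k),
\]
where $h(u,k):=\hat\chi(Lk+u)-\varsigma(u)\hat\chi(Lk)$. Since $\sigma$ is a probability density on $\square_L$, we have $|\varsigma(u)-1|\le C|u|$. By \eqref{rho} and Plancherel's identity, $\|\varsigma\|_2^2\le2/\ep$.

Write $h=h_1+h_2$ with $h_1:=\1_{|u|>1}\hat\chi(Lk+u)$. As $\hat\chi$ is a Schwartz function,
\[
|h_2(u,k)|\le C_\ep(1+L|k|)^{-b}\big(|u|\1_{|u|\le1}+|\varsigma(u)|\1_{|u|>1}\big).
\]
Using $q_R(u/L)\le CL^{d-s}|u|^{s-d}$, the condition $s>-2$ and \eqref{eL}, we get
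\[
\|h_2\|_L^2\le C_\ep\,\eta_L\Big(\int_{|u|\le1}|u|^{s-d+2}du+\|\varsigma\|_2^2\Big)\to0 .
\]
In the term $h_1$, substitute $z=Lk+u$:
\[
\|h_1\|_L^2=\iint\1_{|z/L-k|>1/L}\;q_R(z/L-k)\,|\hat\chi(z)|^2\,dz\,d\Sp(k).
\]
On the domain of integration, $|k|\le|z/L-k|+|z|/L\le(1+|z|)\,|z/L-k|$. By \eqref{peetre}, the integrand is at most $C(1+|z|)^b|\hat\chi(z)|^2\bar q(|k|)$, which is integrable by \eqref{spec}. For $k\neq0$ the integrand tends to $q_R(k)|\hat\chi(z)|^2$. Hence $\|h_1\|_L^2\to\|\chi\|_2^2\int q_R\,d\Sp$. Since $\|\chi\|_2\le1$, we conclude that
\begin{equation}\label{long}
L^{-d}\,\E D_R(M-m\1_G)\le\int q_R\,d\Sp+o(1).
\end{equation}
Adding \eqref{short} and \eqref{long} and using \eqref{spec} gives \eqref{b3}, for $\ep$ small and then $L$ large.
\end{proof}

\subsection{Rounding a measure to a configuration}
In view of Theorem \ref{th:sphere}, we work in $\R^n$ with $n\in\{d,d+1\}$. The definitions of $\phi_t$ and $g_R$, and the formulas \eqref{decomp} and \eqref{DR}, make sense there, and $D_R$ is still nonnegative.

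\begin{lem}\label{lem:round}
Let $K\subset\R^n$ be contained in a cube of side $2^J$. Assume that, for $0\le j\le J$, it meets at most $C_0N2^{-jd}$ of the dyadic subcubes of side $2^j$. Let $M=w\Cc+\rho$ be a measure of mass $N$ carried by $K$, where $\Cc$ is a finite configuration, $0\le w\le1$, and $\rho\ge0$ has no atoms.

Then there is a random $N$-point configuration $X=\Cc^{\rm old}+\Cc^{\rm new}$, with $\Cc^{\rm old}\subset\Cc$, which has the following properties.
\begin{enumerate}
\item $\E\,\Cc^{\rm old}=w\Cc$ and $\E\,\Cc^{\rm new}=\rho$.
\item $\E\,g_R[X]\le g_R[M]$ and $\E D_R(X-M)\le CNR^{-s-a}$ for every $R$, where $C=C(d,s,a,C_0)$.
\item In each dyadic unit cube $\Delta$, the configuration $\Cc^{\rm new}$ has $n_\Delta\le\rho(\Delta)+1$ points. Given $\Cc^{\rm old}$ and all the $n_\Delta$, the new points are independent, and those in $\Delta$ have law $\rho\1_\Delta/\rho(\Delta)$.
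\end{enumerate}
\end{lem}

\begin{proof}
\textbf{The procedure.} In each unit cube $\Delta$ with $\rho(\Delta)>0$, replace $\rho$ by $\lceil\rho(\Delta)\rceil$ independent points of law $\rho\1_\Delta/\rho(\Delta)$. Give each of them the weight $\rho(\Delta)/\lceil\rho(\Delta)\rceil$. We now have finitely many points with weights in $[0,1]$. Label them in a way that does not depend on the sampled positions, and call a point \emph{fractional} if its weight is in $(0,1)$.

A \emph{move} on two fractional points changes their weights $(w_1,w_2)$ into $(w_1+\vartheta,w_2-\vartheta)$. Here $\vartheta$ takes the two values $\min(1-w_1,w_2)$ and $-\min(w_1,1-w_2)$, with the probabilities that make it centered given the past. After a move, at least one of the two points is no longer fractional.

For $j=0,1,\dots,J$ in turn, and in each dyadic cube of side $2^j$, perform moves on the two fractional points with the smallest labels, until at most one fractional point remains in that cube. At the end there is at most one fractional point in total. There is in fact none, because the total mass is an integer. Let $X$ consist of the points of weight $1$.

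The successive measures form a martingale starting from $M$, which gives (1). The moves do not depend on the positions of the new points inside their unit cubes, which gives (3).

\textbf{Short-range energy.} In expectation, the initial sampling multiplies the term $g_R[\rho\1_\Delta]$ by $1-1/\lceil\rho(\Delta)\rceil$ and leaves all the other terms of $g_R[M]$ unchanged. In a move, $\E(w_1+\vartheta)(w_2-\vartheta)\le w_1w_2$, and the products of weights for all other pairs keep their expectation. Since $g_R\ge0$, we obtain $\E g_R[X]\le g_R[M]$.

\textbf{Long-range energy.} The martingale increments are neutral, and they are orthogonal for the quadratic form $\E D_R$. Since $1-e^{-u}\le u^{a/2}$,
\[
D_R(\delta_x-\delta_y)=2\int_R^\infty(1-\phi_t(x-y))\,d\lambda(t)\le C|x-y|^aR^{-s-a}.
\]
Each sampled point contributes at most $CR^{-s-a}$ times its squared weight. So the initial sampling contributes at most $CNR^{-s-a}$.

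A move at level $j$ contributes at most $C2^{ja}R^{-s-a}\E\vartheta^2$. Each move increases the expected sum of the squared weights by $2\E\vartheta^2$, and this sum never exceeds $N$. So level $0$ contributes at most $CNR^{-s-a}$. At a level $j\ge1$, each cube starts with at most $2^n$ fractional points, so there are at most $2^nC_0N2^{-jd}$ moves. Since $a<d$, the series $\sum_j2^{j(a-d)}$ converges, and (2) follows.
\end{proof}

Let $\nu$ be a compactly supported background measure of mass $N$, without atoms and with $g_R*\nu$ bounded. Since $\E X=M$, the terms linear in $X$ keep their expectation. Hence
\begin{equation}\label{round}
\E\,\ER(X-\nu)\le\ER(M-\nu)+CNR^{-s-a}.
\end{equation}

\section{Construction of configurations}\label{sec:constr}
We prove Proposition \ref{prop:up}. We may assume that $|f_i|\le1$ and that every $f_i$ depends only on $x$ and on the configuration in $\square_\ell$. If only the first assertion is wanted, ignore everything below that concerns the entropy or the observables.

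The parameters are chosen in the following order: $R$ large, then $\delta\in(0,\frac12)$ small, then $L$ large, and finally $N\to\infty$. Constants $C$ depend only on $d,s,a,p,\Sigma$ and $\ell$. We shall obtain the three estimates with an error at most $C(R^{-s-a}+|\gamma_R|\delta+\sqrt\delta)$. Since $s+a>0$, this proves the proposition.

\subsection{Reduction to finitely many processes}
\begin{lem}\label{lem:simple}
There are finitely many disjoint Borel sets $E_j\subset\Sigma$, and stationary processes $P_j$ of finite energy and entropy, with intensities $0<m_j\le\inf_{E_j}\mu$, such that the following holds. Set $(\tilde P^x,\tilde m(x)):=(P_j,m_j)$ on $E_j$, and $(\tilde P^x,\tilde m(x)):=(\delta_\varnothing,0)$ elsewhere. Then
\begin{multline*}
\int_\Sigma\Big((\mu-\tilde m)+(\mu-\tilde m)^p+\big|\W(\tilde P^x,\tilde m)-\W(P^x,\mu)\big|\\
+\big|\ent[\tilde P^x]-\ent[P^x]\big|+\|\tilde P^x_\ell-P^x_\ell\|_{TV}\Big)dx\le\delta .
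\end{multline*}
\end{lem}
\begin{proof}
For a.e.\ $x$ with $\mu(x)=0$ we have $P^x=\delta_\varnothing$. The map
\[
x\mapsto\big(\mu(x),\ \W(P^x,\mu(x)),\ \ent[P^x],\ dP^x_\ell/d\Pi^1_\ell\big)
\]
is measurable, with values in the separable space $\R^3\times L^1(\Pi^1_\ell)$. Up to a null set, partition $\{\mu>0\}$ into countably many Borel sets on which this map has small oscillation. Keep finitely many of them, covering all but a set of small measure.

In each kept set, choose $x_j$ with $\mu(x_j)$ below, or close enough to, the essential infimum of $\mu$ on that set. The part of the set where $\mu<\mu(x_j)$ then has small measure. Remove that part to get $E_j$, and set $P_j:=P^{x_j}$.

The discarded sets contribute little, because $\mu^p$, $\W(P^x,\mu(x))$ and $\ent[P^x]$ are integrable on $\Sigma$.
\end{proof}

\subsection{Subdividing the domain and filling the blocks}
Choose $L\ge\max(3,\ell/\delta)$ so large that Proposition \ref{prop:block} applies to every $P_j$. Tile $\R^d$ by cubes $B$ of side $L$. We say that $B$ has \emph{type $j$} if $|B\setminus N^{1/d}E_j|\le L^{s-d-1}$. A block has at most one type. For a block of type $j$ we write $G_B:=B\cap N^{1/d}E_j$ and $m_B:=m_j$.

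Let $E_{j,N}$ be the union of the blocks of type $j$, scaled by $N^{-1/d}$. The averages of $\1_{E_j}$ over the scaled blocks converge to $\1_{E_j}$ in $L^1$. On $E_{j,N}\triangle E_j$ they differ from $\1_{E_j}$ by at least $L^{s-2d-1}$. Hence
\begin{equation}\label{tiles}
|E_{j,N}\triangle E_j|\to0\qquad\text{as }N\to\infty .
\end{equation}

Independently in each block $B$ of type $j$, draw a sample $\Cc_B$ of $P_j$ restricted to $B$. Let $M_B=w\Cc_B+\rho_B$ be the measure on $G_B$ given by Proposition \ref{prop:block}. Put
\[
\Cc:=\sum_B\Cc_B,\qquad\rho_0:=\mu'-\sum_Bm_B\1_{G_B}\ge0,\qquad\rho:=\rho_0+\sum_B\rho_B,\qquad M:=w\Cc+\rho .
\]
The measure $M$ has mass $N$, is carried by $N^{1/d}\Sigma$, and has mean $\mu'$.

Given $\Cc$, let $X=\Cc^{\rm old}+\Cc^{\rm new}$ be obtained from $M$ by Lemma \ref{lem:round}; the constant $C_0$ depends only on $\Sigma$. Define $Q_N$ as the symmetric law under which $X_N'$ is distributed as $X$. Since $\E X=\mu'$, its one-particle marginal is $\mu$.

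Let $\Cc^{\rm del}:=\Cc-\Cc^{\rm old}$ be the deleted points. By \eqref{tiles}, $\rho_0(N^{1/d}\cdot)\to\mu-\tilde m$ in $L^p$. So \eqref{b2} and Lemma \ref{lem:simple} give, for large $N$,
\begin{equation}\label{few}
\begin{gathered}
\E|\Cc^{\rm del}|\le C\delta N,\qquad\E|\Cc^{\rm new}|=\E\int\rho\le C\delta N,\\
\E\int\rho\log\rho\le C\int\rho_0^p+C\,\E\sum_B\int\rho_B^2\le C\delta N .
\end{gathered}
\end{equation}

\subsection{Energy}
We have $M-\mu'=\sum_B\nu_B$, where the measures $\nu_B:=M_B-m_B\1_{G_B}$ are independent, neutral and centered. By \eqref{decomp},
\[
\ER(M-\mu')=\sum_B\ER(\nu_B)+\sum_{B\ne B'}\iint g(x-y)\,d\nu_B(x)\,d\nu_{B'}(y).
\]
Since $\E|\nu_B|\le2m_B\1_B$ and $g$ is locally integrable, Fubini's theorem applies. It shows that each cross term has expectation zero. By \eqref{FR}, \eqref{round}, \eqref{b3} and \eqref{tiles},
\begin{align*}
\limsup_N\frac1N\E_{Q_N}F_N&\le\sum_j|E_j|\big(\W(P_j,m_j)+m_j\gamma_R+\delta\big)-\gamma_R+CR^{-s-a}\\
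&\le\bW(\bP)+C(1+|\gamma_R|)\delta+CR^{-s-a}.
\end{align*}

\subsection{Entropy}
Work in the union $\Omega_N$ of the blocks that meet $N^{1/d}\Sigma$. Its volume is at most $CN$. We compare $(\Cc^{\rm old},\Cc^{\rm del},\Cc^{\rm new})$ with three independent Poisson processes on $\Omega_N$, of intensities $1$, $\delta$ and $\delta$. Relative entropy decreases under measurable maps, so the chain rule gives
\begin{equation}\label{chain}
\Ent(X|\Pi^{1+\delta})\le\Ent(\Cc|\Pi^{1+\delta})+H_1+H_2 .
\end{equation}
Here $H_1$ is the conditional relative entropy of the splitting of $\Cc$ into old and deleted points. The term $H_2$ is that of $\Cc^{\rm new}$, given $\Cc$ and this splitting.

Given $\Cc$, a splitting has reference probability $\delta^{|\Cc^{\rm del}|}(1+\delta)^{-|\Cc|}$. Therefore
\[
H_1\le\E|\Cc|\log(1+\delta)+\E|\Cc^{\rm del}|\log(1/\delta).
\]
By convexity, $H_2$ can only increase if we also condition on the numbers $n_\Delta$. Lemma \ref{lem:round}(3) and \eqref{janossy} then give
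\[
H_2\le\delta|\Omega_N|+\E|\Cc^{\rm new}|\log\frac1\delta+\E\sum_{\Delta:\,\rho(\Delta)>0}\Big(\log n_\Delta!+\frac{n_\Delta}{\rho(\Delta)}\int_\Delta\rho\log\frac\rho{\rho(\Delta)}\Big).
\]
Now $\log n_\Delta!\le n_\Delta\log(1+\rho(\Delta))$ and $\E[n_\Delta|\Cc]=\rho(\Delta)$. Also $u\log(1+1/u)\le\sqrt u$. So the last expectation is at most
\[
\E\int\rho\log\rho+\E\sum_\Delta\sqrt{\rho(\Delta)}\le C\sqrt\delta\,N .
\]
Here we used \eqref{few} and the Cauchy--Schwarz inequality over the at most $CN$ cubes $\Delta$ that meet $N^{1/d}\Sigma$.

Expand the two relative entropies in \eqref{chain} by \eqref{janossy}. The terms $(1+\delta)|\Omega_N|$ and $\E|\Cc|\log(1+\delta)$ cancel, and we are left with
\[
\E\log j_X\le\E\log j_{\Cc}+C\sqrt\delta\,N .
\]
The blocks are independent. A block of type $j$ contributes $\Ent((P_j)_L|\Pi^1_L)-L^d\le L^d(\ent[P_j]-1)$ to $\E\log j_\Cc$. Since $\ent[\delta_\varnothing]=1$, \eqref{tiles} yields
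\[
\limsup_N\frac1N\E\log j_\Cc\le\int_\Sigma\big(\ent[\tilde P^x]-1\big)dx\le\bent(\bP)-|\Sigma|+\delta .
\]
Finally, $\zeta$ vanishes at all the particles, $Q_N$-almost surely. So \eqref{stirling} gives $\Ent_N(Q_N)=\E\log j_X+N+o(N)$. This proves the entropy bound.

\subsection{Distance}
Let $f$ be one of the $f_i$. For a configuration $Z$, let $\Phi(Z):=|\Sigma|^{-1}\int_\Sigma f(x,\theta_{N^{1/d}x}Z)\,dx$, so that $\Emp(f)=\Phi(X)$. Adding or removing one point changes $\Phi$ by at most $2\ell^d/(N|\Sigma|)$. By \eqref{few}, $\E|\Phi(X)-\Phi(\Cc)|\le C\delta$.

The set of $x\in\Sigma$ for which $N^{1/d}x+\square_\ell$ is not contained in a single block has measure at most $C\ell/L\le C\delta$. The rest of the integral $\Phi(\Cc)$ is a sum of $O(N/L^d)$ independent terms of size $O(L^d/N)$, so its variance tends to $0$. By stationarity and \eqref{tiles}, its mean is within $C\delta+o(1)$ of
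\[
|\Sigma|^{-1}\int_\Sigma\E_{\tilde P^x}f(x,\cdot)\,dx .
\]
By Lemma \ref{lem:simple}, this is within $C\delta$ of $\bP(f)$. The proof of Proposition \ref{prop:up} is complete. \qed

\section{Lower bounds on the energy and the entropy}\label{sec:lower}
We prove Proposition \ref{prop:low}.

\subsection{Compactness}
Let $\Lambda$ be a closed cube containing $\Sigma$ and $\{\zeta=0\}$. For $x\in\Lambda$, let $P_N^x$ be the law of $\theta_{N^{1/d}x}X_N'$ under $Q_N$. There are $N$ points, so for $h\ge0$,
\begin{equation}\label{mass}
\int_\Lambda\E_{P_N^x}\Big[\int h\,d\Cc\Big]dx\le\int h .
\end{equation}
Hence the measures $dx\,P^x_N$ on $\Lambda\times\config$ are tight. Along a subsequence they converge weakly to some $dx\,P^x$. By Fatou's lemma, the limit also satisfies \eqref{mass} for continuous $h\ge0$.

Translating the configuration by a fixed vector amounts to shifting $x$ by $O(N^{-1/d})$. Testing against continuous functions, we see that $P^x$ is stationary for a.e.\ $x$. Approximating $\1_\Sigma$ in $L^1(\Lambda)$ by continuous functions shows that $\E_{Q_N}\Emp$ converges weakly to $\bP:=|\Sigma|^{-1}\1_\Sigma\,dx\,P^x$.

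\subsection{Energy}
Fix $t>0$ and let $b_N(x):=(\psi_t*\mu')(N^{1/d}x)$. Up to the factor $\int\psi_t$, this is a mollification of $\mu$. So $b_N\to b:=\mu\int\psi_t$ in $L^1$. By a change of variables,
\[
\E_{Q_N}J_t\ge(2/t)^d\int_\Lambda\E_{P^x_N}\Big[\Big(\int\psi_t\,d\Cc-b_N(x)\Big)^2\Big]dx .
\]
We claim that the law of $\int\psi_t\,d\Cc-b_N(x)$ under $dx\,P_N^x$ converges to that of $\int\psi_t\,d\Cc-b(x)$ under $dx\,P^x$. This is clear if $\psi_t$ is replaced by a continuous compactly supported $\tilde\psi$, and both $b_N$ and $b$ by a continuous $\tilde b$. By \eqref{mass}, these replacements cost at most $\|\psi_t-\tilde\psi\|_1+\|b-\tilde b\|_1+o(1)$ in $L^1$. This proves the claim, and therefore
\begin{equation}\label{Jt}
\liminf_N\E_{Q_N}J_t\ge\int_\Lambda v_t(P^x,\mu(x))\,dx .
\end{equation}

By Lemma \ref{lem:stab}, the first integral in \eqref{FJ} is bounded below. So the second has bounded expectation, and Fatou's lemma gives
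\[
\int_\Lambda\int_1^\infty v_t(P^x,\mu(x))\,d\lambda(t)\,dx<\infty .
\]
By Lemma \ref{lem:W}(1), $P^x$ has intensity $\mu(x)$ for a.e.\ $x\in\Lambda$. In particular $P^x=\delta_\varnothing$ for a.e.\ $x\in\Lambda\setminus\Sigma$.

Lemma \ref{lem:stab} also allows us to use Fatou's lemma in the first integral of \eqref{FJ}. With \eqref{Jt} and $\int\mu=1$, we obtain
\[
\liminf_N\frac1N\E_{Q_N}F_N\ge\int_0^1\!\int_\Lambda\big(v_t(P^x,\mu(x))-\mu(x)\big)dx\,d\lambda+\int_1^\infty\!\!\int_\Lambda v_t(P^x,\mu(x))\,dx\,d\lambda-\gamma_1 .
\]
By Lemma \ref{lem:W}(2) the order of integration can be exchanged, and the right side equals $\bW(\bP)$.

\subsection{Entropy}
Fix $\ell$. Let $u_N(y):=1$ on $N^{1/d}\Lambda+\square_\ell$, and $u_N(y):=\exp(-\beta N^{1-s/d}\zeta(N^{-1/d}y))$ elsewhere. Since $\zeta>0$ a.e.\ outside $\Lambda$, (H2) and dominated convergence give $\int u_N=N|\Lambda|+o(N)$. Moreover $u_N(N^{1/d}x)$ is at least the density of $\pi_N$. By \eqref{janossy} and \eqref{stirling},
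\[
\Ent(X_N'|\Pi^{u_N})\le\Ent_N(Q_N)-N+N|\Lambda|+o(N).
\]
Relative entropy with respect to a Poisson process is superadditive over disjoint sets. Apply this to those cubes of a grid of mesh $\ell$ whose centers lie in $N^{1/d}\Lambda$, and average over the shifts of the grid. We get
\begin{equation}\label{super}
\ell^{-d}\int_\Lambda\Ent\big((P_N^x)_\ell|\Pi^1_\ell\big)\,dx\le\frac1N\Ent_N(Q_N)-1+|\Lambda|+o(1).
\end{equation}
Lemma \ref{lem:top} now gives the convergence in the $\tau$-topology.

Up to a constant factor, the left side of \eqref{super} is a relative entropy with respect to $dx\otimes\Pi^1_\ell$. It is therefore weakly lower semicontinuous. Let $N\to\infty$, and then let $\ell\to\infty$ using Fatou's lemma:
\[
\liminf_N\frac1N\Ent_N(Q_N)-1+|\Lambda|\ge\int_\Lambda\ent[P^x]\,dx=\bent(\bP)+|\Lambda|-|\Sigma| .
\]
This completes the proof of Proposition \ref{prop:low}. \qed

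\section{The sphere: proof of Theorem \ref{th:sphere}}\label{sec:sphere}
Let $\nu_N$ be the area measure of $\mathbb S_N:=N^{1/d}\mathbb S$, which has mass $N$. For an $N$-point configuration $X$ on $\mathbb S_N$, put
\[
F(X):=g[X-\nu_N]=\ER(X-\nu_N)-N\gamma_R .
\]
The potential $g*\nu_N$ is constant on $\mathbb S_N$. So, as in \eqref{split}, the expansion is equivalent to $\min F/N\to e_{d,s}$.

\subsection{Upper bound}
Let $\W(P,1)<\infty$, $R\ge1$ and $\delta>0$. Take $L$ and $M$ from Proposition \ref{prop:block}, with $G=\square_L$.

Let $0<\kappa<1$. We claim that, for large $N$, a part of $\mathbb S_N$ of area at least $(1-\kappa)N$ is a disjoint union of sets $\Phi_B(\square_L)$, where each $\Phi_B$ preserves measure and is $(1+\kappa)$-bi-Lipschitz for the Euclidean distance.

To see this, take a smooth chart near a point of $\mathbb S$. Make it area-preserving by integrating the Jacobian along one coordinate. After composition with a linear map of determinant one, its differential at that point is an isometry, so it is $(1+\kappa)$-bi-Lipschitz on a small ball. Finitely many rotated copies of the image of this ball cover $\mathbb S$. Up to a null set, they can be shrunk to disjoint open sets. Tile each of these, in its chart, by cubes of side $LN^{-1/d}$. This proves the claim.

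Push forward independent copies of $M$ by the maps $\Phi_B$, and keep $\nu_N$ on the rest of the sphere. The resulting measure has mass $N$ and mean $\nu_N$. As in Section \ref{sec:constr}, the cross terms have expectation zero.

As $\kappa\to0$ with $L$ fixed, the expected energy of one block tends to $\E\,\ER(M-\1_{\square_L})$, uniformly in $\Phi_B$. For the part $D_R$, this holds because $g-g_R$ is continuous and $M$ has fixed mass. For the other part, $g_R(\Phi_Bx-\Phi_By)$ lies between $g_R((1+\kappa)(x-y))$ and $g_R((x-y)/(1+\kappa))$. The latter is at most $Cg_{2R}(x-y)$, and $\E\,g_{2R}[M+\1_{\square_L}]<\infty$. So dominated convergence applies.

Lemma \ref{lem:round} applies to $K=\mathbb S_N\subset\R^{d+1}$. Using \eqref{round} and \eqref{b3}, and letting $\kappa\to0$, we obtain
\[
\limsup_N\frac{\min F}N\le\W(P,1)+\delta+CR^{-s-a}.
\]
Hence $\limsup_N\min F/N\le e_{d,s}$.

\subsection{Lower bound}
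Let $X$ be a minimizer, and pass to a subsequence along which $F(X)/N$ tends to its lower limit. The potential $g_R*\nu_N$ is constant on $\mathbb S_N$, and this constant tends to $\int_{\R^d}g_R$. Since $D_R\ge0$,
\begin{equation}\label{sphlow}
\frac{F(X)}N\ge\frac{g_R[X]}N-\int_{\R^d}g_R-\gamma_R+o(1).
\end{equation}
In particular $g_R[X]/N$ is bounded.

Rotate $X$ uniformly at random, and place $\mathbb S_N$ so that it is tangent to $\R^d\times\{0\}$ at the origin. The resulting random configuration has mean measure $\nu_N$. For every continuous compactly supported $u\ge0$,
\[
\E\sum_{i\ne j}u(x_i)\,g_R(x_i-x_j)=\frac{g_R[X]}N\int u\,d\nu_N .
\]
As $g_R$ is bounded away from zero on bounded sets, the number of points in a bounded set has bounded second moment. So a subsequence converges in law to a point process $P$ on $\R^d$ of intensity $1$. This process is stationary, because translations along $\R^d$ are locally uniform limits of rotations of $\mathbb S_N$.

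By Fatou's lemma, $\liminf g_R[X]/N\ge U_P(g_R)$ for every $R$. Then \eqref{sphlow} and \eqref{WR} give $\liminf F(X)/N\ge\W(P,1)\ge e_{d,s}$.

\subsection{The constant}
Let $\mathbb L$ be the $E_8$ lattice or the Leech lattice, both of covolume one, and set $\Theta(t):=\sum_{x\in\mathbb L}\phi_t(x)$. Universal optimality \cite{CKMRV}, applied to Gaussians, states the following. Every discrete closed set $\Cc\subset\R^d$ with $|\Cc\cap B_r|/|B_r|\to1$ satisfies
\[
\liminf_{r\to\infty}\frac1{|B_r|}\sum_{x\ne y\in\Cc\cap B_r}\phi_t(x-y)\ge\Theta(t)-1 ,
\]
where $B_r$ is the ball of radius $r$ centered at the origin.

Let $\W(P,1)<\infty$. By the ergodic theorem, the density of $\Cc$ exists almost surely. Its variance is $\Sp(\{0\})=0$, so it equals $1$. Fatou's lemma then gives $U_P(\phi_t)\ge\Theta(t)-1$. If $P$ has multiple points, we first displace all the points independently within a small ball, and then let its radius tend to $0$.

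Thus $v_t(P,1)\ge\Theta(t)-t^d$ for all $t$, with equality for the uniformly shifted lattice. It follows that
\[
e_{d,s}=c_s\mathcal A(s)-\gamma_1,\qquad
\mathcal A(s):=\int_0^1\big(\Theta(t)-1-t^d\big)\frac{dt}{t^{s+1}}+\int_1^\infty\big(\Theta(t)-t^d\big)\frac{dt}{t^{s+1}} .
\]
For $s>d$, the function $\zeta_{\mathbb L}(s)=\sum_{x\in\mathbb L\setminus\{0\}}|x|^{-s}$ satisfies
\[
\tfrac12\pi^{-s/2}\Gamma(s/2)\,\zeta_{\mathbb L}(s)=\int_0^\infty(\Theta(t)-1)\frac{dt}{t^{s+1}} .
\]
By Poisson summation, $\Theta(t)-t^d$ decays exponentially at infinity. Splitting the integral at $t=1$ shows that its meromorphic continuation to $s<d$ is $\mathcal A(s)-1/s$. For $s\ne0$ this gives $e_{d,s}=\operatorname{sgn}(s)\zeta_{\mathbb L}(s)$. Expanding at $s=0$ gives
\[
\zeta_{\mathbb L}'(0)=\mathcal A(0)-\tfrac12(\gamma_{\rm Euler}+\log\pi)=e_{d,0}.
\]
This completes the proof. \qed

\end{document}
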